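\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\bx}{\mathbf{x}}\newcommand{\by}{\mathbf{y}}\newcommand{\bd}{\mathbf{d}}
\newcommand{\bn}{\mathbf{n}}\newcommand{\be}{\mathbf{e}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\ri}{\mathrm{i}}\newcommand{\re}{\mathrm{e}}\newcommand{\rd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}\newcommand{\GO}{\mathrm{GO}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

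\title{Frequency-uniform approximation of scattering\\ by nontrapping polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In this paper we study plane wave scattering by a sound-soft polygon, or finite union of polygons, assuming only that the obstacle is nontrapping. We prove that the total field is bounded uniformly in the frequency, and that its normal derivative is the geometrical optics approximation plus finitely many diffracted waves with explicit phases and non-oscillatory analytic amplitudes. Consequently a hybrid numerical-asymptotic $hp$ space attains accuracy $\epsilon$ with $O(\log^2(1/\epsilon))$ degrees of freedom, independently of the frequency. We also give a Galerkin method that needs no coercivity assumption and only $O(\log^{3/2}(1/\epsilon))$ unknowns, again independently of the frequency. Earlier analyses of polygons allowed at most isolated right-angled notches, and required the number of unknowns to grow with the frequency. Our analysis rests on an exact integral equation for the waves travelling between corners, which is coercive up to a compact term that vanishes at high frequency.
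\end{abstract}

\section{Introduction}

When a wave of wavenumber $k$ is scattered by a two-dimensional obstacle, a piecewise polynomial approximation of the solution on the boundary $\Gamma$ needs a number of degrees of freedom at least proportional to $k$. Hybrid numerical-asymptotic (HNA) methods, reviewed in \cite{CGLS}, avoid this by writing the unknown as
\begin{equation}\label{ansatz}
V(\bx,k)\approx V_0(\bx,k)+\sum_{m=1}^M V_m(\bx,k)\,\re^{\ri k\psi_m(\bx)},\qquad \bx\in\Gamma .
\end{equation}
Ray theory supplies $V_0$ and the phases $\psi_m$, and only the amplitudes $V_m$ are approximated by piecewise polynomials. To justify such a method one must show that finitely many phases account for all the oscillation, with bounds on the amplitudes that are explicit in $k$.

For sound-soft convex polygons this was done in \cite{CL,HLM}. Chandler-Wilde, Hewett, Langdon and Twigger \cite{CHLT} treated a class $\mathcal C$ of nonconvex polygons, in which every re-entrant corner is a right angle and no point of $\Gamma$ sees more than three corners. Under a coercivity assumption, known to hold if the polygon is also star-like, they obtained Galerkin error bounds that decay like $\re^{-c\sqrt N}$ in the number $N$ of degrees of freedom but grow algebraically in $k$. Thus $N=O(\log^2k)$ maintains accuracy. Their bounds involve the supremum $M(u)$ of the modulus of the total field, which is $O(k^{1/2}\log^{1/2}k)$ for star-like polygons \cite{HLM}. They conjectured that $M(u)=O(1)$ on $\mathcal C$ \cite[Remark 3.3]{CHLT}, and sketched, without proof, an extension to other re-entrant angles.

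The aim of this paper is to remove both the restrictions on angles and visibility and the growth with $k$. For every nontrapping polygon we prove the following, with constants independent of $k\ge k_0$ and of the incident direction.
\begin{enumerate}[(i)]
\item $M(u)\le C$ (Theorem \ref{thm:M}), which settles the conjecture.
\item A representation \eqref{ansatz} holds exactly (Theorem \ref{thm:reg}), and the associated $hp$ space has best approximation error at most $C\re^{-c\sqrt N}$ (Theorem \ref{thm:best}).
\item A Galerkin method with $N$ unknowns computes the solution with error at most $C\re^{-cN^{2/3}}$, with no further assumption (Theorem \ref{thm:gal}).
\end{enumerate}
To our knowledge these statements are new even for convex polygons.

The main difficulty is multiple diffraction. A diffracted wave may be diffracted again indefinitely, and when one corner lies on a shadow boundary of another the successive contributions need not get smaller as $k$ grows. The half-plane and quarter-plane Green's functions used in \cite{CHLT} are then of no help. Instead we assign an unknown spectrum of plane waves to each billiard trajectory joining two corners, and derive a closed system for these spectra. The interactions that are not small are described by Hardy space projections, and the nontrapping condition makes them nilpotent. This gives coercivity.

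The paper is organised as follows. In \S\ref{sec:prob} we state the problem and describe the rays. The regularity results are stated in \S\ref{sec:reg} and proved in \S\ref{sec:proof}. We deduce best approximation estimates in \S\ref{sec:hp} and Galerkin error estimates in \S\ref{sec:gal}. In \S\ref{sec:disc} we show that our asymptotic description fails in the presence of a periodic billiard trajectory.

We close this section with some remarks on related work. Hewett \cite{He} showed, for the class $\mathcal C$, that shadow boundaries can be handled by mesh grading in place of special functions, and we adopt that idea. For collinear screens $N=O(\log^2k)$ is proved in \cite{HLC}. Gibbs, Chandler-Wilde, Langdon and Moiola \cite{GCLM} treat several obstacles, with an HNA space on one convex polygon and conventional spaces on the rest. They bound $M(u)$ algebraically in $k$ for nontrapping polygons with no three collinear corners, for which the resolvent estimate is due to Baskin and Wunsch \cite{BW}. We use the same doubling of the domain as \cite{BW}. Our diffraction kernel is the classical one of Sommerfeld. Exact multiple diffraction series for straight reflectors were found by Hannay and Thain \cite{HT}, adapting work of \v{S}\v{t}ov\'{\i}\v{c}ek \cite{St}, and iterating our system formally gives a series of their type. Bernard \cite{Be} has derived Fredholm equations for the Sommerfeld--Maliuzhinets spectra of polygons. Our contribution is the frequency-uniform solution theory and its consequences.

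\section{Problem statement and ray geometry}\label{sec:prob}

Let $\Omega\subset\R^2$ be a finite union of bounded open polygons with disjoint closures (we call $\Omega$ a polygon), such that $D:=\R^2\setminus\overline\Omega$ is connected. Let $\Gamma:=\partial\Omega$, let $\bn$ be the unit normal pointing into $D$, and fix an open disc $B_R\supset\overline\Omega$ centred at the origin. For a corner $\bP$ with exterior angle $\omega_\bP\in(0,2\pi)\setminus\{\pi\}$ put
\[
\delta_\bP:=\max(0,1-\pi/\omega_\bP)\in[0,1/2).
\]
Given $u^i(\bx)=\re^{\ri k\bx\cdot\bd}$ with $|\bd|=1$, we seek $u\in H^1_{\rm loc}(\overline D)$ such that
\begin{equation}\label{bvp}
\Delta u+k^2u=0\ \text{ in }D,\qquad u=0\ \text{ on }\Gamma,
\end{equation}
and $u-u^i$ satisfies the Sommerfeld radiation condition. This problem and its Neumann counterpart are uniquely solvable \cite[\S2]{CGLS}. We write $M(u):=\sup_D|u|$.

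\begin{defn}\label{def:nt}
The polygon $\Omega$ is \emph{nontrapping} if the billiard trajectories in $\overline D\cap B_R$ that meet no corner have bounded length.
\end{defn}

Unlike \cite{BW,GCLM}, we allow collinear corners. Every star-like polygon is nontrapping: if $\bx\cdot\bn\ge0$ on $\Gamma$, then $\bx\cdot\dot\bx$ increases at unit rate along a trajectory and does not decrease at reflections. So is every member of the classes $\mathcal C\subset\mathcal C'$ of \cite[Definitions 3.1 and 8.1]{CHLT}. There each pocket between $\Omega$ and its convex hull is a triangle, which a trajectory leaves for good after boundedly many reflections.

Until \S\ref{sec:disc} we assume that $\Omega$ is nontrapping and that $k\ge k_0$, where $k_0>0$ is arbitrary. Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $\Omega$, $R$ and $k_0$.

Let $X$ be the surface obtained by gluing two copies of $\overline D$ (the \emph{sheets}) along $\Gamma$. We identify the first sheet with $\overline D$, and denote by $\iota$ the map exchanging the sheets. Away from the corners $X$ is flat and oriented, and its straight lines project to billiard trajectories. Near a corner $\bP$ it is a cone, with anticlockwise polar angle $\theta\in\R/2\omega_\bP\Z$. We write $\equiv$ for equality modulo $2\omega_\bP$.

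A \emph{ray} $g$ is an oriented straight path in $X$, with an end point and with no corner in its interior, of one of two kinds.
\begin{itemize}
\item An \emph{incident} ray comes from infinity on the first sheet in the direction $\bd$. Continuing the function $\bx\cdot\bd$ along it at unit rate gives a value $\psi_g$ at its end.
\item A \emph{diffracted} ray starts at a corner.
\end{itemize}
We write $g\to\bx$ if $g$ ends at $\bx$. If $\bx$ is not a corner, the direction of $g$ at $\bx$, in an oriented flat chart, is written $\be(\phi_g)$, where $\be(\zeta):=(\cos\zeta,\sin\zeta)$. A ray $a$ ending at a corner is an \emph{arrival} there, and $\beta_a$ is the polar angle from which it arrives. A diffracted arrival $\gamma$ is a \emph{link}, with length $\ell_\gamma$ and initial polar angle $\theta_\gamma$. In particular each side gives two links.

Define matrices $\Pi_\pm$, indexed by the links, by $(\Pi_\pm)_{\gamma\gamma'}=1$ if $\gamma$ starts where $\gamma'$ ends and $\theta_\gamma\equiv\beta_{\gamma'}\pm\pi$, and $(\Pi_\pm)_{\gamma\gamma'}=0$ otherwise.

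\begin{lem}\label{lem:geom}
\begin{enumerate}[(i)]
\item A ray crosses $\Gamma$ at most $C$ times. The number $n_L$ of links is finite, and at most $C$ rays end at any point.
\item $\Pi_\pm$ have at most one nonzero entry in each row and column, and $\Pi_\pm^\nu=0$ for some integer $\nu\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) A straight segment of small fixed length either crosses $\Gamma$ at most once, or lies in the cone about a corner $\bP$. In the latter case it subtends an angle less than $\pi$, so crosses $\Gamma$ at most $1+\pi/\omega_\bP$ times. Definition \ref{def:nt} therefore bounds the number of crossings, and only finitely many sequences of sides can occur. Unfolding by reflections shows that a ray is determined by this sequence, its source, its initial sheet and its end point.

(ii) A link is determined by its initial angle at its first corner, and also by its arrival angle at its last. A chain of links continuing one another at the angle $+\pi$ (respectively $-\pi$) can be displaced slightly to its right (left). The result is a straight path over $B_R$ that meets no corner, so the chain has bounded length.
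\end{proof}

\section{High frequency behaviour and regularity}\label{sec:reg}

With sums over incident rays only, the geometrical optics approximations to $u$ and to $\partial u/\partial\bn$ are
\[
u_\GO(\bx):=\sum_{g\to\bx}\re^{\ri k\psi_g}-\sum_{g\to\iota\bx}\re^{\ri k\psi_g},\qquad
\Psi(\bx):=2\ri k\sum_{g\to\bx}\bn\cdot\be(\phi_g)\,\re^{\ri k\psi_g}.
\]
At points of $\Gamma$ we use the chart that is the identity on the first sheet.

\begin{thm}\label{thm:M}
For all $k\ge k_0$ and all $\bd$,
\[
M(u)\le C,\qquad \|u-u_\GO\|_{L^2(D\cap B_R)}\le Ck^{-1/4}.
\]
\end{thm}

To describe the boundary solution, fix a side, parametrised by arc length as $\bx(s)$, $0<s<L$. From the circle of directions at each corner $\bP$ delete the initial angles of the links, and the shadow boundary angles $\beta_a\pm\pi$ of all arrivals at $\bP$. The lines leaving $\bP$ through one of the remaining open arcs meet no corner, so they all cross the same sequence of sides. Each crossing of our side sweeps out an open interval $J_m\subset(0,L)$. After unfolding, the rays reaching $J_m$ come from an image $\bP_m^*$ of $\bP$ that is not on the line containing the side. Put
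\[
r_m(s):=|\bx(s)-\bP_m^*|,\qquad m=1,\dots,M.
\]
These data do not depend on $k$. By Lemma \ref{lem:geom} and its proof, $M\le C$ and the points $\bP^*_m$ lie in a finite set independent of $\bd$. For an interval $J$ we write $d_J(s):=\dist(\Re s,\partial J)$ and
\[
\Delta(J):=\{s\in\C:\ \Re s\in J,\ |\Im s|<c_*d_J(s)\},
\]
where $c_*\in(0,1)$ is a sufficiently small constant depending only on $\Omega$.

\begin{thm}\label{thm:reg}
For all $k\ge k_0$, all $\bd$, and all but finitely many $s\in(0,L)$,
\begin{equation}\label{rep}
\frac{\partial u}{\partial\bn}(\bx(s))=\Psi(\bx(s))+v^+(s)\re^{\ri ks}+v^-(L-s)\re^{-\ri ks}+\sum_{m=1}^M1_{J_m}(s)\,v_m(s)\,\re^{\ri kr_m(s)},
\end{equation}
where
\begin{enumerate}[(i)]
\item $v^\pm$ are analytic in $|\arg s|<\pi/4$ and, with $\delta^+:=\delta_{\bx(0)}$ and $\delta^-:=\delta_{\bx(L)}$,
\[
|v^\pm(s)|\le\begin{cases}Ck|ks|^{-\delta^\pm},&|ks|\le1,\\ Ck|ks|^{-1/2},&|ks|\ge1;\end{cases}
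\]
\item $v_m$ is analytic in $\Delta(J_m)$, where $|v_m(s)|\le Ck\,(1+k^{1/2}d_{J_m}(s))^{-1}$.
\end{enumerate}
\end{thm}

\begin{rem}
The terms in \eqref{rep} are indexed by the last corner at which a wave was diffracted, so each amplitude contains diffraction of all orders. The bounds (i) are those of \cite[Theorems 3.2 and 3.6]{CHLT} without the factor $M(u)$. The bound (ii) describes a diffracted wave of relative size $k^{-1/2}$, rising to order one in Fresnel zones of width $k^{-1/2}$. It remains valid when such zones overlap each other or contain corners.
\end{rem}

\section{Proof of Theorems \ref{thm:M} and \ref{thm:reg}}\label{sec:proof}

We first outline the argument. We build a solution $U$ on $X$ as a sum over rays, each carrying a superposition of plane waves with complex directions. In \S\ref{sec:corner} we define and estimate the operators $K_\phi$ that turn an arriving superposition into a diffracted one. Consistency along the links gives the system of \S\ref{sec:system}. In \S\ref{sec:field} we show that any solution of this system yields $u$, and that the homogeneous system has only the trivial solution. In \S\ref{sec:finish} we solve the system and read off the theorems.

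\subsection{Diffraction at a single corner}\label{sec:corner}

For $|\Im t|<1$ let $W(t):=2\arcsin(\re^{-\ri\pi/4}t/\sqrt2)$, so that
\[
\cos W(t)=1+\ri t^2,\qquad W'(t)=\sqrt2\,\re^{-\ri\pi/4}(1+\ri t^2/2)^{-1/2}.
\]
The curve $\Sigma:=W(\R)$ is the steepest descent path from $-\pi/2+\ri\infty$ to $\pi/2-\ri\infty$. As $\arg W'\in(-\pi/2,-\pi/4]$ on $\R$,
\begin{equation}\label{cone}
|\Re(w-\tilde w)|\le|\Im(w-\tilde w)|,\qquad w,\tilde w\in\Sigma .
\end{equation}
For $|\Im t|\le1/2$, with $\asymp$ denoting comparability,
\begin{equation}\label{Wb}
\begin{gathered}
|W'|\asymp(1+|t|)^{-1},\qquad \re^{|\Im W|}\asymp1+|t|^2,\\
|\sin W|\le C|t|(1+|t|),\qquad c\min(|t|,1)\le|W|\le C|t|.
\end{gathered}
\end{equation}
We parametrise $\Sigma$ by $w=w(\tau):=W(\tau/\sqrt k)$, $\tau\in\R$. Then
\[
\re^{\ri kr\cos w}=\re^{\ri kr}\re^{-r\tau^2}.
\]
Functions on $\Sigma$ are regarded as functions of $\tau$, and $\langle h,\chi\rangle:=\int_\R h\chi\,\rd\tau$.

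Let $Y$ be the space of tempered distributions whose Fourier transforms lie in $L^2+L^\infty$, with the sum norm. It contains the Dirac mass $\delta_0$. It also contains, with uniformly bounded norms, the functions $q_z(\tau):=(\tau-z)^{-1}$ for non-real $z$ and their limits $q_{\pm\ri0}$. Multiplication by a Gaussian is bounded on $Y$. Since $\|\hat\chi\|_1\le C\|\chi\|_2^{1/2}\|\chi'\|_2^{1/2}$,
\begin{equation}\label{pair}
|\langle f,\chi\rangle|\le C\|f\|_Y\big(\|\chi\|_2+\|\chi\|_2^{1/2}\|\chi'\|_2^{1/2}\big).
\end{equation}
Let $G_0:=\re^{-\ell_0\tau^2/2}$, where $\ell_0$ is the length of the shortest link. A \emph{packet} is a distribution $\mu=G_0f$ with $f\in Y$, and we put $\|\mu\|_*:=\|f\|_Y$. We shall also use the Hardy projections
\[
H_\pm f(\tau):=\frac12f(\tau)\pm\frac1{2\pi\ri}\,\mathrm{p.v.}\!\int\frac{f(\tilde\tau)}{\tilde\tau-\tau}\,\rd\tilde\tau .
\]
These are Fourier multipliers, and are complementary orthogonal projections on $L^2(\R)$. We have $H_\pm q_z=q_z$ and $H_\mp q_z=0$ if $\pm\Im z<0$ or $z=\mp\ri0$.

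Fix a corner $\bP$, and put $\lambda:=\pi/\omega_\bP$, $Z:=\{\pm\pi\}+2\omega_\bP\Z$ and
\[
\cD(z):=\frac{\lambda}{2\pi\ri}\,\frac{\sin\lambda\pi}{\cos\lambda z-\cos\lambda\pi}.
\]
Let $\eps_\pm(\phi):=1$ if $\phi\equiv\pm\pi$, and $\eps_\pm(\phi):=0$ otherwise. If $\lambda$ is an integer then $\cD=0$ and $\eps_+=\eps_-$. Otherwise $\cD$ has simple poles at the points of $Z$, with residues $(\eps_--\eps_+)/(2\pi\ri)$, and decays like $\re^{-\lambda|\Im z|}$.

Call $\phi\in\C$ \emph{admissible} if $|\Im\phi|\le\frac12\dist(\Re\phi,Z)$. Every real $\phi$ is admissible. For admissible $\phi$ define
\[
K_\phi\mu(\tau):=\frac{\eps_+(\phi)+\eps_-(\phi)}2\,\mu(\tau)+w'(\tau)\,\mathrm{p.v.}\!\int\cD\big(\phi+w(\tau)-w(\tilde\tau)\big)\mu(\tilde\tau)\,\rd\tilde\tau .
\]
By \eqref{cone} the kernel is singular only if $\phi\in Z$ and $\tau=\tilde\tau$. For a packet $\mu$ this formula is understood by transposition: $\langle K_\phi\mu,\chi\rangle=\langle\mu,B\rangle$, where
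\begin{equation}\label{B}
B(\tilde w):=\frac{\eps_++\eps_-}2\,\chi(\tilde w)+\mathrm{p.v.}\!\int_\Sigma\cD(\phi+w-\tilde w)\chi(w)\,\rd w .
\end{equation}
Suppose that $\chi$ is analytic and rapidly decreasing within a fixed distance of $\Sigma$. Moving the contour in \eqref{B} to $\Sigma\pm\alpha$, and accounting for the half residue, gives, for real $\phi$ and small $\alpha>0$,
\begin{equation}\label{shift}
\langle K_{\phi\pm\alpha}\mu,\chi(\cdot\pm\alpha)\rangle=\langle K_\phi\mu,\chi\rangle-\eps_\mp(\phi)\langle\mu,\chi\rangle .
\end{equation}

\begin{lem}\label{lem:K}
\begin{enumerate}[(i)]
\item For each fixed real $\phi$ we have $K_\phi=\eps_+H_++\eps_-H_-+R_\phi$, where $R_\phi$ has kernel $k^{-1/2}\varrho(\tau/\sqrt k,\tilde\tau/\sqrt k)$. The function $\varrho(t,\tilde t)$ is independent of $k$, and is analytic and polynomially bounded when $|\Im t|$ and $|\Im\tilde t|$ are sufficiently small.
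\item Uniformly in real $\phi$, $K_\phi\delta_0$ is the sum of at most two terms $\alpha q_z$, with $|\alpha|,|z|\le1$, and a function analytic and bounded by $C(1+|\tau|)^C$ in $|\Im\tau|<c$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We have
\[
\varrho(t,\tilde t)=W'(t)\,\cD\big(\phi+W(t)-W(\tilde t)\big)-\frac{\eps_--\eps_+}{2\pi\ri\,(t-\tilde t)} .
\]
In a thin strip, \eqref{cone} and \eqref{Wb} keep the argument of $\cD$ away from every pole other than $\phi$ itself. Since $t$ is a constant multiple of $\sin(W(t)/2)$, also
\[
|t-\tilde t|\le C(1+|t|+|\tilde t|)\,|W(t)-W(\tilde t)| .
\]
Hence $(t-\tilde t)\varrho$ is analytic and polynomially bounded. It vanishes on $t=\tilde t$, so the claim follows in a thinner strip.

(ii) For $\phi\in Z$ use (i) and $H_\pm\delta_0=\mp q_{\mp\ri0}/(2\pi\ri)$. For $\phi\notin Z$ we have $K_\phi\delta_0=k^{-1/2}W'(t)\cD(\phi+W(t))$ with $t=\tau/\sqrt k$. This is bounded in a thin strip, unless $\phi$ is close to a pole $\phi+W(t_0)$ of $\cD$, where $t_0\in\re^{\ri\pi/4}\R$ is small. In that case it becomes bounded on subtracting $\pm q_z/(2\pi\ri)$ with $z=\sqrt k\,t_0$. If $|z|>1$ then $q_z$ is itself bounded in $|\Im\tau|<1/2$.
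\end{proof}

The next lemma is the source of all our bounds on the field.

\begin{lem}\label{lem:est}
Let $\phi$ be admissible, $\rho:=\dist(\phi,Z)$, $|\arg r|\le\pi/4$ and $\kappa:=k|r|>0$. Let $A_0(w)$ be analytic and bounded by $1$ within unit distance of $\Sigma$, and let $A_1(w):=\sin w$ and $A_2(w):=\cos w-1$. Then, for every packet $\mu$,
\[
\big|\langle K_\phi\mu,A_j\re^{-r\tau^2}\rangle\big|\le C\|\mu\|_*\times
\begin{cases}\kappa^{-j/2}(1+\rho\kappa^{1/2})^{-1},&\kappa\ge1,\\ 1,&\kappa\le1,\ j=0,\\ \kappa^{-\delta_\bP},&\kappa\le1,\ j=1,2.\end{cases}
\]
The pairing is analytic in $r$, and in $\phi$ in the interior of the admissible set.
\end{lem}
\begin{proof}
Put $\chi(w):=A_j(w)\re^{\ri kr(\cos w-1)}$ and $\eta:=c_1\min(1,\kappa^{-1/2})$, with $c_1>0$ small. For real $t$ and complex $|\alpha|\le\eta$, the addition formula and \eqref{Wb} give
\[
\cos(W(t)+\alpha)-1=\ri t^2+O(\eta^2+\eta|t|+\eta t^2).
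\]
Hence, at the point $W(t)+\alpha$,
\begin{equation}\label{chi}
|\chi|\le C|A_j|\,\re^{-\kappa t^2/2},\qquad |A_j|\le C\min\{(\eta+|t|+t^2)^j,\,1+t^2\}.
\end{equation}

Suppose first that $\cD\ne0$. Take $\alpha=\pm\eta$, directed away from the point of $Z$ nearest to $\phi$. If $\phi\in Z$, take the sign for which $\eps_\mp(\phi)=0$. Moving the contour as for \eqref{shift},
\[
B(\tilde w)=\int_\Sigma\cD(\phi+\alpha+w-\tilde w)\,\chi(w+\alpha)\,\rd w .
\]
Put $\hat\rho:=\rho+\eta\le C$. For each $z\in Z$ the number $\zeta=\phi+\alpha-z$ satisfies $|\Im\zeta|\le\frac23|\Re\zeta|$ and $|\zeta|\ge c\hat\rho$. By \eqref{cone}, the argument of $\cD$ is therefore at distance at least $c(\hat\rho+|w-\tilde w|)$ from $Z$.

If $\kappa\ge1$, it follows that for $i=0,1$
\begin{equation}\label{Bb}
|B^{(i)}(\tilde w)|\le C\eta^j\int_\R\frac{\re^{-\kappa t^2/4}\,\rd t}{(\hat\rho+|W(t)-\tilde w|)^{1+i}}\le\frac{C\eta^{j+1}}{(\hat\rho+|\tilde w|)^{1+i}},
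\end{equation}
where we used $\hat\rho+|\tilde w|\le(1+C|t|/\eta)(\hat\rho+|W(t)-\tilde w|)$. With $\Xi:=\eta^{j+1}/\hat\rho$ and $\vartheta:=\hat\rho\sqrt k$, \eqref{Wb} turns this into
\[
|\partial_\tau^iB|\le C\,\Xi\,\vartheta^{-i}(1+|\tau|)^2(1+|\tau|/\vartheta)^{-1-i}.
\]
Thus $\|G_0B\|_2\le C\Xi\min(1,\vartheta^{1/2})$ and $\|(G_0B)'\|_2\le C\Xi\max(1,\vartheta^{-1/2})$. By \eqref{pair}, $|\langle\mu,B\rangle|\le C\Xi\|\mu\|_*$, which is the required bound.

If $\kappa\le1$ then $\eta=c_1$. The exponential decay of $\cD$ and \eqref{Wb} give, for $i=0,1$,
\[
|B^{(i)}(W(\tilde t))|\le C(1+\tilde t^2)^\lambda\int_\R(1+t^2)^{-\lambda-1/2}\,|A_j|\,\re^{-\kappa t^2/2}\,\rd t .
\]
The integral is at most $C$ if $j=0$, and at most $C\kappa^{-\delta_\bP}$ if $j\ge1$ (recall that $\lambda\ne1$). Now apply \eqref{pair} again.

If $\cD=0$, then either $B=0$, or $\rho=0$ and $B=\chi$. In the latter case \eqref{chi} and Cauchy's estimate give the final bound in \eqref{Bb} for $\kappa\ge1$, and $|B^{(i)}(W(t))|\le C(1+t^2)$ for $\kappa\le1$. We conclude as before. Analyticity follows from that of the integrand in \eqref{B}.
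\end{proof}

\subsection{The corner system}\label{sec:system}

We attach a distribution $\mu_g$ to every ray. If $g$ is incident, $\mu_g:=\re^{\ri k\psi_g}\delta_0$. If $g$ leaves the corner $\bP$ at the angle $\theta$ and has length $r$, we require that
\begin{equation}\label{mu}
\mu_g=\re^{\ri kr}\re^{-r\tau^2}h_{\bP,\theta},\qquad h_{\bP,\theta}:=\sum_{a\to\bP}K_{\theta-\beta_a}\mu_a ,
\end{equation}
where $K$ is formed with the angle $\omega_\bP$. Since links are themselves arrivals, \eqref{mu} contains a closed system for them. Put
\[
G:=\diag(\re^{-\ell_\gamma\tau^2/2}),\qquad\Lambda:=\diag(\re^{\ri k\ell_\gamma}),
\]
and write $(\mu_\gamma)=\Lambda Gf$. By Lemma \ref{lem:K}(i) the system for the vector $f$ is
\begin{equation}\label{sys}
\cB f=b,\qquad \cB:=\cB_0-G\cR G,\qquad \cB_0:=I-G\cU G .
\end{equation}
Here
\[
\cU:=(H_+\Pi_++H_-\Pi_-)\Lambda,
\]
and $\cR_{\gamma\gamma'}:=\re^{\ri k\ell_{\gamma'}}R_{\theta_\gamma-\beta_{\gamma'}}$ if $\gamma'$ ends where $\gamma$ starts, with $\cR_{\gamma\gamma'}:=0$ otherwise. The data are
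\[
b_\gamma:=\re^{-\ell_\gamma\tau^2/2}\sum_a\re^{\ri k\psi_a}K_{\theta_\gamma-\beta_a}\delta_0,
\]
summed over the incident arrivals at the first corner of $\gamma$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ denote the inner product and norm of $L^2(\R)^{n_L}$.

\begin{lem}[Coercivity]\label{lem:coer}
We have $\|\cB_0\|\le2$ and $\Re(\cB_0f,f)\ge\|f\|^2/(2\nu^2)$. The operator $G\cR G$ is compact and $\|G\cR G\|\le Ck^{-1/2}$. Both operators depend norm-continuously on $k$.
\end{lem}
\begin{proof}
On the orthogonal ranges of $H_\pm$ the operator $\cU$ acts as the matrices $\Pi_\pm\Lambda$. By Lemma \ref{lem:geom}(ii), $\|\cU\|\le1$ and $\cU^\nu=0$, so $\|(I-\cU)^{-1}\|\le\nu$. Hence, for every $v$,
\[
2\Re((I-\cU)v,v)\ge\|(I-\cU)v\|^2\ge\nu^{-2}\|v\|^2 .
\]
Taking $v=Gf$, and noting that $\|Gf\|\le\|f\|$,
\[
\Re(\cB_0f,f)=\|f\|^2-\|Gf\|^2+\Re((I-\cU)Gf,Gf)\ge\|f\|^2/(2\nu^2).
\]
Only finitely many angles occur in $\cR$. So Lemma \ref{lem:K}(i) shows that $G\cR G$ has Hilbert--Schmidt norm at most $Ck^{-1/2}$. Continuity follows by dominated convergence.
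\end{proof}

\subsection{From the corner system to the field}\label{sec:field}

In this subsection $f\in Y^{n_L}$ solves either \eqref{sys} or $\cB f=0$. In the second, homogeneous, case all incident rays are omitted. Every arrival then carries a packet, \eqref{mu} defines $\mu_g$ for all rays, and we set
\begin{equation}\label{U}
U(\bx):=\sum_{g\to\bx}\langle\mu_g,1\rangle
\end{equation}
for $\bx\in X$ not a corner. The set of rays in this sum changes as $\bx$ crosses a shadow boundary. The next lemma shows that the resulting jumps cancel.

\begin{lem}\label{lem:local}
Suppose that $\bx_0$ is not a corner. Let $m$ be $2\pi$-periodic, and analytic and bounded within some fixed distance of the curves $\phi_g+\Sigma$, $g\to\bx_0$. Then, for $\bx$ near $\bx_0$,
\begin{equation}\label{local}
\sum_{g\to\bx}\langle\mu_g,m(\phi_g+w)\rangle=\sum_{g\to\bx_0}\big\langle\mu_g,\,m(\phi_g+w)\,\re^{\ri k(\bx-\bx_0)\cdot\be(\phi_g+w)}\big\rangle .
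\end{equation}
\end{lem}
\begin{proof}
Only finitely many unfoldings occur. So, for $\bx$ near $\bx_0$, each ray ending at $\bx$ has nearly the direction $\phi_0$ of exactly one ray $g_0\to\bx_0$. Once unfolded, it either starts on the backward extension of $g_0$, or is an incident ray parallel to $g_0$. We show that the group of rays associated with $g_0$ contributes the $g_0$ term on the right of \eqref{local}. If $g_0$ is incident, or if $\bx$ lies on the line of $g_0$, the group has one member and the claim is immediate.

Otherwise let $g_0$ leave $\bP_1$ at the angle $\theta_1$, and suppose that $\bx$ lies to its left. For $j=1,2,\dots$, let $a_j$ be the arrival at $\bP_j$ with $\theta_j\equiv\beta_{a_j}-\pi$, if there is one. If $a_j$ is a link, let $\bP_{j+1}$ and $\theta_{j+1}$ be its initial corner and angle; otherwise stop. The process terminates by Lemma \ref{lem:geom}(ii). The group consists of one ray from each $\bP_j$, together with a parallel incident ray if the process stops at an incident arrival.

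Unfold the chain along a straight line and put
\[
\chi_j(w):=m(\phi_0+w)\,\re^{\ri k(\bx-\bP_j)\cdot\be(\phi_0+w)} .
\]
The ray from $\bP_j$ to $\bx$ leaves at an angle $\theta_j+\alpha_j$, with $\alpha_j>0$ small. By \eqref{mu} and \eqref{shift} it contributes
\[
\langle h_{\bP_j,\theta_j+\alpha_j},\chi_j(\cdot+\alpha_j)\rangle=\langle h_{\bP_j,\theta_j},\chi_j\rangle-\langle\mu_{a_j},\chi_j\rangle,
\]
the last term being absent if there is no $a_j$. If $a_j$ is a link then $\chi_{j+1}=\re^{\ri k\ell_{a_j}\cos w}\chi_j$, so the system \eqref{sys} gives
\[
\langle\mu_{a_j},\chi_j\rangle=\langle h_{\bP_{j+1},\theta_{j+1}},\chi_{j+1}\rangle .
\]
If $a_j$ is incident then $\langle\mu_{a_j},\chi_j\rangle$ equals the contribution of the parallel incident ray. The sum therefore telescopes to $\langle h_{\bP_1,\theta_1},\chi_1\rangle$, which is the $g_0$ term. If $\bx$ lies to the right, use $\beta_{a_j}+\pi$ and the other sign in \eqref{shift}.
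\end{proof}

\begin{lem}\label{lem:field}
If $f$ solves \eqref{sys}, then $u=U-U\circ\iota$ in $D$. In the homogeneous case $U=0$.
\end{lem}
\begin{proof}
By \eqref{local} with $m=1$, $U$ is a smooth solution of the Helmholtz equation away from the corners, and
\begin{equation}\label{grad}
\nabla U(\bx)=\ri k\sum_{g\to\bx}\big\langle\mu_g,\ \be(\phi_g)\cos w+\be(\phi_g+\pi/2)\sin w\big\rangle .
\end{equation}
In this proof $k$ is fixed. Lemmas \ref{lem:geom} and \ref{lem:est} show that $U$ is bounded and that $\nabla U=O(r^{-1/2})$ at distance $r$ from a corner. So $U$ is locally in $H^1$.

Let $|\bx|\to\infty$ on either sheet, and put $\hat\bx:=\bx/|\bx|$. Every ray ending at $\bx$, other than the unreflected incident ray, comes from $B_R$. For such a ray $\hat\bx\cdot\be(\phi_g)=1+O(|\bx|^{-2})$ and $\hat\bx\cdot\be(\phi_g+\pi/2)=O(|\bx|^{-1})$. By \eqref{grad} and Lemma \ref{lem:est}, it contributes $O(|\bx|^{-1})$ to $(\hat\bx\cdot\nabla-\ri k)U$. The unreflected incident ray contributes $u^i$ on the first sheet, except in a shadow of bounded width, where $(\hat\bx\cdot\nabla-\ri k)u^i=O(|\bx|^{-2})$. Thus $U-u^i$ satisfies the radiation condition on the first sheet, and $U$ does so on the second.

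Hence $U-U\circ\iota$ solves \eqref{bvp} and $U+U\circ\iota$ solves the Neumann problem, in the homogeneous case with $u^i$ replaced by $0$. Uniqueness completes the proof.
\end{proof}

\begin{lem}\label{lem:inj}
$\cB$ is invertible on $L^2(\R)^{n_L}$, and $\|\cB^{-1}\|\le C$ for $k\ge k_0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:coer}, $\cB$ is Fredholm of index zero and continuous in $k$, and it is uniformly coercive for large $k$. So it suffices to prove injectivity. Let $f\in L^2(\R)^{n_L}$ satisfy $\cB f=0$. Then $U=0$ by Lemma \ref{lem:field}, and $\mu_g\in L^1\cap L^2$ for every $g$.

Fix $\bx$, not a corner, and a direction $\phi$ different from that of every ray ending at $\bx$. The line $\by(s):=\bx-s\,\be(\phi)$, $s\ge0$, meets no corner, so it escapes to infinity. We use a chart unfolded along it. Let $z:=\phi+w(\tau_0)$ with $\tau_0\ne0$ real, and put
\[
V(\by;z):=\sum_{g\to\by}\Big\langle\mu_g,\cot\frac{\phi_g+w-z}2\Big\rangle .
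\]
No ray ending at $\by(s)$ has direction $\phi$, so Lemma \ref{lem:local} applies there with $m(\zeta)=\cot\frac{\zeta-z}2$. From the identity
\[
\big(\cos(\zeta-\phi)-\cos(z-\phi)\big)\cot\frac{\zeta-z}2=-\sin(\zeta-\phi)-\sin(z-\phi)
\]
we obtain, along the line,
\[
\be(\phi)\cdot\nabla V-\ri k\cos(z-\phi)V=-\be(\phi+\pi/2)\cdot\nabla U-\ri k\sin(z-\phi)U=0 .
\]
Hence $|V(\by(s);z)|=\re^{s\tau_0^2}|V(\bx;z)|$. On the other hand, as $s\to\infty$ the directions of the rays ending at $\by(s)$ tend to $\phi+\pi$. By \eqref{cone} the cotangents are then uniformly bounded within unit distance of $\Sigma$, so $V(\by(s);z)$ stays bounded by Lemma \ref{lem:est}. Therefore $V(\bx;z)=0$.

Varying $\phi$ and $\tau_0$, we see that $V(\bx;\cdot)$ vanishes off the disjoint curves $\phi_g+\Sigma+2\pi\Z$, $g\to\bx$. It is a Cauchy integral over these curves, so the Plemelj jump formula gives $\mu_g=0$ for every $g\to\bx$. Taking $\bx$ on the link $\gamma$ gives $f_\gamma=0$.
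\end{proof}

\subsection{Completion of the proofs}\label{sec:finish}

The data $b$ have poles, which approach the real axis when a corner approaches a shadow boundary of the incident wave. We remove them explicitly. Call a function of $\tau$, possibly depending on $k$ and $\bd$, \emph{regular} if it is analytic and bounded by $C\re^{-c|\tau|^2}$ in $|\Im\tau|<c$. By Lemma \ref{lem:K}(ii),
\[
b=G\sum_j\mathbf b_jq_{z_j}+\text{a regular function},
\]
with at most $C$ terms, $|z_j|\le1$, and $\mathbf b_j\in\C^{n_L}$ bounded. Choosing for each $j$ the sign for which $H_\pm q_{z_j}=q_{z_j}$, define
\begin{equation}\label{fs}
f^{\rm s}:=G\sum_j\big(I-\Pi_\pm\Lambda G(z_j)^2\big)^{-1}\mathbf b_j\,q_{z_j}.
\end{equation}
The matrices $\Pi_\pm\Lambda G(z_j)^2$ are bounded and nilpotent, so the inverses exist and are bounded.

\begin{prop}\label{prop:sol}
The system \eqref{sys} has a solution $f=f^{\rm s}+f^{\rm r}$ with $f^{\rm r}$ regular. In particular $\|\mu_a\|_*\le C$ for every arrival $a$.
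\end{prop}
\begin{proof}
We use two facts.
\begin{enumerate}[(a)]
\item If $v$ is analytic in a strip, with bounded $L^2$ norms on horizontal lines, then so is $\cU v$, because $\cU$ is a bounded Fourier multiplier. Hence $G\cU v$ is regular.
\item If $v$ is bounded in $Y^{n_L}$, then $G\cR Gv$ is regular, by Lemma \ref{lem:K}(i) and \eqref{pair}.
\end{enumerate}
For $|z|\le1$ write $G^2q_z=G(z)^2q_z+(G^2-G(z)^2)q_z$. The last term is entire and satisfies the hypothesis of (a). So, for bounded $\mathbf c\in\C^{n_L}$,
\[
\cB(G\mathbf c\,q_z)=G\big(I-\Pi_\pm\Lambda G(z)^2\big)\mathbf c\,q_z+\text{a regular function}.
\]
Thus $b^{\rm r}:=b-\cB f^{\rm s}$ is regular. Put $f^{\rm r}:=\cB^{-1}b^{\rm r}$, so that $\|f^{\rm r}\|\le C$ by Lemma \ref{lem:inj}. By (b), $v:=\cB_0f^{\rm r}=b^{\rm r}+G\cR Gf^{\rm r}$ is regular.

To see that $f^{\rm r}$ is regular we use the device of Combes and Thomas \cite{CT}. The operator $\cB_0(z):=I-G(\cdot+z)\,\cU\,G(\cdot+z)$ is analytic in $z$, and $\|\cB_0(z)-\cB_0\|\le C|z|$ for $|z|\le1$. By Lemma \ref{lem:coer}, $\cB_0(z)^{-1}v(\cdot+z)$ is a bounded analytic $L^2$-valued function for $|z|<c$. For real $z$ it equals $f^{\rm r}(\cdot+z)$, since $\cU$ commutes with translations. Hence $f^{\rm r}$ continues analytically to a strip, with bounded $L^2$ norms on horizontal lines. By (a), $f^{\rm r}=v+G\cU Gf^{\rm r}$ is regular.
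\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M}]
Take $f$ from Proposition \ref{prop:sol}, so that $u=U-U\circ\iota$. The sum \eqref{U} has at most $C$ terms. The incident terms have modulus one and give $u_\GO$. By Lemma \ref{lem:est}, a diffracted term is bounded by
\[
C\sum_{a\to\bP}\big(1+\sqrt{kr}\,\dist(\theta-\beta_a,Z)\big)^{-1}\le C .
\]
This proves that $M(u)\le C$. Integrating the square of this bound with respect to $r\,\rd r\,\rd\theta$ over $r\le C$ gives at most $Ck^{-1/2}$, which proves the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
On $\Gamma$ we have $\partial u/\partial\bn=2\bn\cdot\nabla U$, which we evaluate by \eqref{grad}. The incident rays give $\Psi$. For all but finitely many $s$, the diffracted rays ending at $\bx(s)$ are the two that run along the side, and one for each $m$ with $s\in J_m$.

The ray running along the side from $\bP=\bx(0)$, at the angle $\theta$, contributes $v^+(s)\re^{\ri ks}$, where
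\[
v^+(s)=\pm2\ri k\,\langle h_{\bP,\theta},\sin w\,\re^{-s\tau^2}\rangle .
\]
The other end is similar, and Lemma \ref{lem:est} with $j=1$ gives (i).

The ray associated with $J_m$, leaving its corner $\bP$ at the angle $\theta(s)$, contributes $v_m(s)\re^{\ri kr_m(s)}$, where
\[
v_m(s)=2\ri k\sum_{a\to\bP}\big\langle K_{\theta(s)-\beta_a}\mu_a,\ \big(p_1(s)\cos w+p_2(s)\sin w\big)\,\re^{-r_m(s)\tau^2}\big\rangle
\]
and $p_1(s),p_2(s)$ are the components of $\bn$ along and across the ray. The point $\bP_m^*$ belongs to a fixed finite set and is off the line of the side. So $r_m$, $\theta$, $p_1$ and $p_2$ extend analytically to a fixed complex neighbourhood of $[0,L]$, in which $p_1,p_2$ are bounded, $|r_m|\asymp1$, $|\arg r_m|\le\pi/4$ and $|\theta'|\asymp1$. By construction, $\theta(s)-\beta_a\notin Z$ for $s\in J_m$. Hence, if $c_*$ is small and $s\in\Delta(J_m)$, then $\theta(s)-\beta_a$ lies in the interior of the admissible set, at distance at least $c\,d_{J_m}(s)$ from $Z$. Lemma \ref{lem:est} gives (ii).
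\end{proof}

\section{$hp$ approximation space and best approximation}\label{sec:hp}

As in \cite{CHLT} we approximate the scaled remainder
\[
\varphi:=\frac1k\Big(\frac{\partial u}{\partial\bn}-\Psi\Big).
\]
Our $\Psi$ is the discontinuous geometrical optics term, and following \cite{He} we grade the meshes towards the shadow boundaries.

Fix $\sigma\in(0,1)$ and $c_0>0$, and let $p\ge0$ and $n\ge\max(1,c_0p)$ be integers. Divide an interval $J$ at the points at distance $\sigma^i|J|/2$, $i=0,\dots,n-1$, from either end. Let $\mathcal P_{p,n}(J)$ be the space of piecewise polynomials of degree at most $p$ on this mesh, extended by zero. Let $V_{N,k}\subset L^2(\Gamma)$ be the sum, over all sides, of the spaces
\[
\re^{\pm\ri ks}\,\mathcal P_{p,n}((0,L)),\qquad \re^{\ri kr_m(s)}\,\mathcal P_{p,n}(J_m),\quad m=1,\dots,M .
\]
Its dimension satisfies $N\le Cn(p+1)$. We use Bernstein's classical estimate, stated for example in \cite[Lemma 5.2]{CHLT}.

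\begin{lem}\label{lem:bern}
Let $v$ be analytic, with $|v|\le1$, inside the ellipse whose foci are the ends of $J$ and whose semi-axes sum to $\rho|J|/2$, where $\rho>1$. Then some polynomial of degree at most $p$ approximates $v$ on $J$ with uniform error at most $2\rho^{-p}/(\rho-1)$.
\end{lem}

\begin{thm}\label{thm:best}
Let $\max_\bP\delta_\bP\le\delta<1/2$. Then, for all $k\ge k_0$ and all $\bd$,
\[
\inf_{v\in V_{N,k}}\|\varphi-v\|_{L^2(\Gamma)}\le Ck^{-\delta/2}\,\re^{-cp},
\]
where $C,c>0$ depend only on $\Omega$, $k_0$, $\sigma$, $c_0$ and $\delta$.
\end{thm}
\begin{proof}
Let $v$ be any of the amplitudes $v^+$, $v^-(L-\cdot)$, $v_m$ in \eqref{rep}, and let $J$ be its interval. By Theorem \ref{thm:reg},
\[
|v(s)|/k\le Ck^{-\delta/2}d_J(s)^{-\delta},\qquad s\in\Delta(J).
\]
On the two end elements we approximate $v/k$ by zero, with $L^2$ error at most $Ck^{-\delta/2}\sigma^{n(1/2-\delta)}$. Any other element, of length $h$, has an ellipse with fixed $\rho>1$ that lies in $\Delta(J)$ and on which $d_J\ge ch$. By Lemma \ref{lem:bern} the $L^2$ error on that element is at most $Ck^{-\delta/2}h^{1/2-\delta}\rho^{-p}$. The lengths $h$ form geometric progressions, so summation gives the result.
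\end{proof}

With $n$ proportional to $p$, accuracy $\epsilon$ thus requires only $N=O(\log^2(1/\epsilon))$, whatever the frequency. For comparison, the bound in \cite[Theorem 5.6]{CHLT} holds on $\mathcal C$, under an a priori assumption on $\partial u/\partial\bn$, and has the prefactor $M(u)k^{-\delta_*}+\log^{1/2}(2+k)$ with $0<\delta_*<1/2$.

\section{Galerkin methods}\label{sec:gal}

The space $V_{N,k}$ can be used in the boundary element method of \cite[\S6]{CHLT}. If $\bx\cdot\bn\ge c>0$ on $\Gamma$, the star-combined operator of \cite{SCGS} has norm $O(k^{1/2})$ on $L^2(\Gamma)$, and is coercive with a constant independent of $k$. C\'ea's lemma and Theorem \ref{thm:best} then give the following.

\begin{cor}
For every polygon with $\bx\cdot\bn\ge c>0$ on $\Gamma$, the Galerkin approximation to $\varphi$ in $V_{N,k}$ for the star-combined equation has $L^2(\Gamma)$ error at most $Ck^{(1-\delta)/2}\re^{-cp}$, with $\delta$, $C$ and $c$ as in Theorem \ref{thm:best}.
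\end{cor}

The exponent of $k$ can be taken arbitrarily close to $1/4$, whereas that in \cite[Corollary 6.4]{CHLT} exceeds $1/2$. To remove both the growth in $k$ and the star-like condition, we apply the Galerkin method to the corner system instead.

For $p\ge1$ let $S_N\subset L^2(\R)^{n_L}$ consist of the vectors whose entries are polynomials of degree at most $p$ on $[-p^{1/3},p^{1/3}]$ and vanish elsewhere. Its dimension is $N=n_L(p+1)$. With $f^{\rm s}$ given by \eqref{fs}, we seek $f_N\in S_N$ such that
\begin{equation}\label{gal}
(\cB f_N,v)=(b-\cB f^{\rm s},v)\qquad\text{for all }v\in S_N .
\end{equation}
Assign the packets $\Lambda G(f^{\rm s}+f_N)$ to the links, and use \eqref{mu} for the diffracted rays that do not end at corners. Substituting in \eqref{U} and in the right-hand side of \eqref{grad} then defines approximations $u_N$ and $\varphi_N$ to $u$ and $\varphi$. The far field pattern
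\[
F(\hat\bx):=-\int_\Gamma\re^{-\ri k\hat\bx\cdot\by}\,(\Psi+k\varphi)(\by)\,\rd s(\by)
\]
is approximated by $F_N$, obtained by replacing $\varphi$ with $\varphi_N$.

\begin{thm}\label{thm:gal}
There is an $N_0$, depending only on $\Omega$ and $k_0$, such that for all $N\ge N_0$, $k\ge k_0$ and $\bd$ the problem \eqref{gal} has a unique solution, and
\[
\|u-u_N\|_{L^\infty(D)}+\|\varphi-\varphi_N\|_{L^2(\Gamma)}+k^{-1}\|F-F_N\|_{L^\infty(\mathbb S^1)}\le C\,\re^{-cN^{2/3}} .
\]
In an orthonormal basis the Galerkin matrix has condition number at most $C$. For $k$ larger than some $k_1$ depending only on $\Omega$, no restriction on $N$ is needed.
\end{thm}
\begin{proof}
Let $Q_N$ be the orthogonal projection onto $S_N$. Jackson's theorem, applied to smooth functions of compact support, shows that $Q_N\to I$ strongly. We claim that
\begin{equation}\label{stab}
\|Q_N\cB v\|\ge c\|v\|,\qquad v\in S_N,\ N\ge N_0,\ k\ge k_0 .
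\end{equation}
By Lemma \ref{lem:coer} there is a $k_1$ such that $\cB$ is uniformly coercive for $k\ge k_1$, and then \eqref{stab} holds for every $N$. If the claim failed for $k_0\le k\le k_1$, there would be $N_j\to\infty$, $k_j\to k$ and unit vectors $v_j\in S_{N_j}$ with $v_j\rightharpoonup v$ and $Q_{N_j}\cB v_j\to0$, where $\cB$ may be taken at the limit $k$ by continuity. Then $\cB v=0$, so $v=0$ by Lemma \ref{lem:inj}. Compactness gives $G\cR Gv_j\to0$, and hence $(\cB_0v_j,v_j)\to0$. This contradicts Lemma \ref{lem:coer}.

Since $\|\cB\|\le C$, \eqref{stab} gives unique solvability, the bound on the condition number, and
\[
\|f^{\rm r}-f_N\|\le C\inf_{v\in S_N}\|f^{\rm r}-v\| .
\]
Put $A:=p^{1/3}$. As $f^{\rm r}$ is regular, Lemma \ref{lem:bern} applies on $[-A,A]$ with $\rho=1+c/A$. The infimum is therefore at most
\[
C\big(A^{3/2}\re^{-cp/A}+\re^{-cA^2}\big)\le C\re^{-cN^{2/3}} .
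\]
The errors $u-u_N$ and $\varphi-\varphi_N$ are given by the same sums as $u$ and $\varphi$, with no incident rays and with the packets $\Lambda G(f^{\rm r}-f_N)$ on the links. The bounds in the proofs of Theorems \ref{thm:M} and \ref{thm:reg} used only Lemma \ref{lem:est}, and are linear in the norms of the packets. So both errors are at most $C\|f^{\rm r}-f_N\|$ in the stated norms. The far field estimate follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{rem}
The matrix in \eqref{gal} is independent of $\bd$ and contains no oscillatory integrals, since $k$ enters only through the numbers $\re^{\ri k\ell_\gamma}$ and the smooth kernels of Lemma \ref{lem:K}(i). Theorem \ref{thm:gal} assumes exact integration. We have not analysed quadrature errors or carried out numerical experiments.
\end{rem}

\section{Discussion: trapping polygons}\label{sec:disc}

We finally ask whether the nontrapping hypothesis can be dropped. Consider the following two properties.
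\begin{enumerate}[(A)]
\item $M(u)$ is bounded uniformly in $k\ge1$ and $\bd$.
\item For each unit vector $\be$ and almost every $\bd$, $\re^{-\ri k\bx\cdot\be}u\to0$ weakly in $L^2(D\cap B_R)$ as $k\to\infty$.
\end{enumerate}
Both follow from the conclusions of Theorem \ref{thm:M}. For (B), note that $u_\GO$ is a finite sum of plane waves restricted to sets independent of $k$, and that their directions differ from $\be$ for all but finitely many $\bd$.

\begin{prop}\label{prop:trap}
If some periodic billiard trajectory in $\overline D$ avoids the corners, then \emph{(A)} and \emph{(B)} cannot both hold.
\end{prop}
\begin{proof}
We use the familiar bouncing ball quasimodes. The trajectory lifts to a closed straight line in $X$. This lies in a band of parallel closed lines of the same length $\ell$, with coordinates $y_1\in\R/\ell\Z$ along the band and $y_2$ across it. Passing to a thin sub-band on one side of the original line, we may assume that the passages through any point of the band and of its image under $\iota$ have distinct directions.

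Let $\chi(y_2)$ be a nonzero smooth function supported in the band, and put $k_j:=2\pi j/\ell$. Let $\tilde\xi_j(\bx)$ be the sum of $\chi(y_2)\re^{\ri k_jy_1}$ over the passages through $\bx$, and put $\xi_j:=\tilde\xi_j-\tilde\xi_j\circ\iota$. Then $\xi_j$ lies in the domain of the Dirichlet Laplacian $-\Delta_D$, and $\|(\Delta+k_j^2)\xi_j\|_{L^2(D)}\le C$. Moreover $\xi_j$ is a finite sum of terms $\chi_i(\bx)\re^{\ri k_j(\bx\cdot\be_i+c_i)}$, with $\chi_i$ bounded, supported in $B_R$ and independent of $j$. Overlapping terms have different directions, so $\|\xi_j\|_{L^2(D)}$ has a positive limit by the Riemann--Lebesgue lemma.

By the spectral theorem there are intervals $I_j\ni k_j^2$ of fixed length such that $\|1_{I_j}(-\Delta_D)\xi_j\|\ge c$ for large $j$. The expansion in generalised eigenfunctions (see, e.g., \cite[Chapter 4]{Leis}) states that
\[
\|1_{I_j}(-\Delta_D)\xi_j\|_{L^2(D)}^2=\frac1{8\pi^2}\int_{k^2\in I_j}\int_{\mathbb S^1}\big|(\xi_j,u)_{L^2(D)}\big|^2\,\rd\bd\,\rd(k^2).
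\]
So the inner integral is at least $c$ at some wavenumbers $k=k_j+O(1/k_j)$. But (A) and (B) imply that, along this sequence, $(\xi_j,u)_{L^2(D)}$ is bounded and tends to zero for almost every $\bd$. This contradicts the dominated convergence theorem.
\end{proof}

Thus the description of the field as finitely many geometrical optics waves plus a bounded, decaying correction holds for all nontrapping polygons, and fails for all polygons with a periodic trajectory. Our arguments do not decide the case of trapping polygons with no such trajectory, if any exist. Nor do they exclude efficient approximation under trapping by spaces that also contain the trapped modes.

\end{document}
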